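\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{importedtheorem}[theorem]{Imported theorem}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\PPSZ}{\textnormal{\textsc{PPSZ}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\One}{\mathrm{One}}
\newcommand{\Two}{\mathrm{Two}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tu}{\widetilde u}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\hF}{\widehat F}

\begin{document}

\title{A Circulation Analysis of PPSZ for 3-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The PPSZ algorithm assigns the variables of a formula in random order and guesses a value only when no small set of clauses implies one. On 3-CNF formulas, its classical analysis gives success probability about $2^{-p_0n}$, where $p_0=2\ln2-1$. For uniquely satisfiable inputs, Scheder and then Jiang and Cai lowered this exponent by amounts below $0.00007$. We lower it by $0.006$.

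The earlier analyses correlate the positions of selected variables and must then bound the damage done inside every clause tree. We perturb the random order by a circulation, which changes the order of arrival but preserves the distribution of the assigned set at each time. Every forcing probability is then taken under a product measure, and irregular degrees need no separate treatment.

It follows that the unmodified algorithm, at a fixed implication strength, solves Unique-$3$-SAT in time $O^*(1.30161^n)$ and general $3$-SAT in time $O^*(1.30635^n)$. The previous bases were $1.306969598$ and $1.307031578$. These results concern PPSZ itself; the recently announced subexponential algorithms for $3$-SAT are asymptotically faster. Our proof also shows that a 3-CNF formula has at most $1.30161^n$ sufficiently isolated solutions, which strengthens the PPSZ lower bound for depth-three circuits of bottom fan-in three.
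\end{abstract}

\section{Introduction}\label{sec:intro}

The satisfiability coding lemma of Paturi, Pudl\'ak, and Zane~\cite{PPZ} shows that an isolated solution of a CNF formula of small width has a short description. Flipping a variable $x$ in such a solution falsifies some clause, called critical for $x$. If the values are listed in random order, then $x$ often comes last among the variables of that clause, and its value can be omitted. Paturi, Pudl\'ak, Saks, and Zane~\cite{PPSZ} shortened the description by allowing inferences from several clauses. Their argument yields an algorithm for satisfiability, a bound on the number of well-separated solutions, and a lower bound for depth-three circuits. One exponent governs all three.

The algorithm $\PPSZ_w$ visits the variables in a uniformly random order. If at most $w$ clauses of the residual formula imply a value for the current variable, the variable is \emph{forced} to that value. Otherwise it is \emph{guessed} by a fair coin. Let $\alpha$ be a satisfying assignment, and let $G(\pi)$ be the number of guesses on the run that follows $\alpha$ in the order $\pi$. Then
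\begin{equation}\label{eq:success}
 \Prb[\PPSZ_w(F)=\alpha]=\E_\pi\bigl[2^{-G(\pi)}\bigr].
\end{equation}
When $\alpha$ is the only solution of a 3-CNF formula, each variable is guessed with probability at most $p_0+o(1)$ as $w\to\infty$, where $p_0=2\ln2-1$. Jensen's inequality gives the base $2^{p_0}=1.3070319\ldots$.

Scheder~\cite{Scheder,SchederFull} showed that this bound is not tight. He evaluates the number of guesses under an auxiliary distribution on orders and pays for its relative entropy. Jiang and Cai~\cite{JC} refined his estimates and reduced the exponent to $p_0-0.0000687793$. To our knowledge, this is the best previous guarantee for PPSZ or any of its variants on Unique-$3$-SAT.

The role of this exponent changed in October 2026, when two manuscripts announced algorithms for $3$-SAT with running time $2^{O(n\log\log n/\sqrt{\log n})}$~\cite{Anthropic,OpenAI}; see~\cite{DL,Majdoddin} for accounts of them. Our bounds do not compete with that running time, and no analysis of $\PPSZ_w$ can, since the algorithm has exponentially hard instances~\cite{PST}. A fast algorithm, however, neither determines the success probability of PPSZ nor limits how many isolated solutions a 3-CNF formula can have. These are the questions studied here.

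Two difficulties keep the earlier gains small. A correlation that helps one variable changes the probabilities in the clause trees of many others, and this damage has to be bounded at every depth. Moreover, a variable may occur in arbitrarily many critical clauses, so regular and irregular formulas need different estimates. Our analysis avoids both difficulties.

\subsection{Our results}

Throughout, the strength $w$ is a constant, and $O^*$ hides polynomial factors.

\begin{theorem}[Unique-$3$-SAT]\label{thm:main}
Let $\gamma=0.006$. There are $w_0$ and $n_0$ such that the following holds for $w\ge w_0$ and $n\ge n_0$. If $\alpha$ is the only satisfying assignment of a 3-CNF formula $F$ on $n$ variables, then
\[
 \Prb[\PPSZ_w(F)=\alpha]\ge2^{-p_0n+\gamma n}.
\]
Repeating $\PPSZ_w$ therefore solves Unique-$3$-SAT in randomized time $O^*(1.30161^n)$.
\end{theorem}

The proof tolerates a set of variables that need not have critical clauses, at a cost linear in its size. Combined with a theorem of Scheder and Steinberger~\cite{SS}, this transfers about one eighth of the gain to all satisfiable formulas.

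\begin{corollary}[General $3$-SAT]\label{cor:general}
Let $\eta=0.00076$. For all sufficiently large $w$ and $n$, every satisfiable 3-CNF formula $F$ on $n$ variables has
\[
 \Prb[\PPSZ_w(F)\text{ succeeds}]\ge2^{-p_0n+\eta n}.
\]
Repeating $\PPSZ_w$ therefore solves $3$-SAT in randomized time $O^*(1.30635^n)$.
\end{corollary}

The table lists the bases known for the unmodified algorithm. The general-case entry in its second row is the one computed in~\cite{JC}.
\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
analysis & Unique-$3$-SAT & general $3$-SAT\\
\midrule
classical~\cite{PPSZ,Hertli11,SS} & $1.307032$ & $1.307032$\\
Scheder~\cite{SchederFull} & $1.306972377$ & $1.307031594$\\
Jiang and Cai~\cite{JC} & $1.306969598$ & $1.307031578$\\
this paper & $1.30161$ & $1.30635$\\
\bottomrule
\end{tabular}
\end{center}
Our gain in the exponent is more than $87$ times that of~\cite{JC} in the unique case, and more than $2000$ times in the general case. The new general bound is also below the previous unique bound.

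Call a solution \emph{$d$-isolated} if no other solution lies within Hamming distance $d$ of it. The proof needs only this local form of uniqueness.

\begin{corollary}[Isolated solutions]\label{cor:isolated}
There is a constant $d$ such that, for large $n$, every 3-CNF formula on $n$ variables has at most $2^{(p_0-\gamma)n}$ solutions that are $d$-isolated. Hence an OR of 3-CNF formulas that accepts exactly a binary code of size $2^{n-o(n)}$ and minimum distance greater than $d$, such as a suitable BCH code, consists of at least $2^{0.6197n}$ formulas for large $n$.
\end{corollary}

The corresponding exponent in~\cite{PPSZ} is $1-p_0=0.6137\ldots$.

\subsection{Overview of the analysis}

View the random order as a set $S$ of assigned variables that grows over time. At time $t$, it contains each variable independently with probability $t$. The proof has three ingredients.

The first is a perturbation that preserves this distribution. The process can pass from $S$ to $S\cup\{x,y\}$ by adding either variable first. Moving probability from one route to the other does not change the law of $S$ at any time. It does change the number of guesses if $(x\vee\bar y\vee\bar z)$ is a critical clause and $z\in S$, because $x$ is forced on the route where $y$ comes first. Proposition~\ref{prop:circ} bounds the success probability in terms of any such \emph{circulation}. Only unforced variables contribute to the bound, because the arrival time of a forced variable hardly matters.

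The second ingredient is an explicit circulation. For a critical clause $(x\vee\bar y\vee\bar z)$, it slows $x$ by a constant factor as long as $x$ is unforced. In exchange, it adds noise of mean zero to the rates of $y$ and $z$. The noise terms of different clauses are orthogonal, so their costs add, however many clauses share a variable.

The third ingredient handles short cycles. The noise at $y$ depends on whether $x\in S$, and it can do harm if $x$ helps to force $y$. We let a variable send noise only when it has a single critical clause. That clause is satisfied once $y=0$, so a refutation of $y=0$ that passes through $x$ must find another clause. This raises the forcing probability of $y$ enough to offset the harm. The variables that send no noise are forced more often than in the classical analysis, which gives them a gain of their own.

Section~\ref{sec:prelim} fixes the notation and states the circulation inequality. Section~\ref{sec:unique} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:isolated}, and Section~\ref{sec:general} proves Corollary~\ref{cor:general}. Appendix~\ref{app:forcing} proves the forcing estimates, Appendix~\ref{app:numbers} evaluates three elementary integrals, and Appendix~\ref{app:circ} proves the circulation inequality.

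\subsection{Related work}

Hertli~\cite{Hertli11} extended the classical bound to formulas with many solutions. Scheder and Steinberger~\cite{SS} simplified his argument and showed that any gain in the unique case gives some gain in general. Modified algorithms that beat the classical bound are due to Hertli~\cite{Hertli14} and to Hansen, Kaplan, Zamir, and Zwick~\cite{HKZZ}, whose base for Unique-$3$-SAT is $1.306995$. In the other direction, Pudl\'ak, Scheder, and Talebanfard~\cite{PST} constructed uniquely satisfiable 3-CNF formulas on which $\PPSZ_w$ needs about $2^{n/3}$ runs. The true exponent thus lies between $1/3$ and $0.3803$.

The closest works are~\cite{Scheder,SchederFull,JC}. From Scheder we take the plan of analyzing the unchanged algorithm through a fictitious order. We also take from him the observations that a second critical clause, or a tree node with one child, increases the forcing probability. In particular, Proposition~\ref{prop:forcing}(d) adapts his bonus for two critical clauses, a case also exploited in~\cite{Hertli14}. The padding of short clauses and the finite-strength statement of the Scheder--Steinberger theorem follow~\cite{JC}. The clause-tree recursion comes from~\cite{PPSZ}, as does the idea of summing over solutions while moving the variables that identify each solution forward.

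Divergence-free flows are standard in the large deviation theory of Markov chains~\cite{BFG}, and Appendix~\ref{app:circ} uses the logarithmic transformation of stochastic control~\cite{Fleming}. What is new here is the circulation inequality for PPSZ, the circulation itself, and the treatment of cycles in Lemmas~\ref{lem:bonus} and~\ref{lem:mixture}. We use none of the numerical estimates of~\cite{SchederFull,JC}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Isolated solutions}

Let $F$ be a 3-CNF formula on a set $V$ of $n\ge3$ variables, and let $\alpha$ satisfy $F$. After renaming literals, $\alpha$ is the all-ones assignment. Fix $L\subseteq V$ and put $W=V\setminus L$. We say that $\alpha$ is \emph{$d$-isolated outside $L$} if flipping any nonempty set of at most $d$ variables of $W$ falsifies $F$. For Theorem~\ref{thm:main}, the reader may take $L=\emptyset$.

Delete tautologies, and replace every short clause by all of its sign extensions to some three variables. The resulting formula $\hF$ is equivalent to $F$, and each of its clauses has three distinct variables. Since each clause of $\hF$ follows from one clause of $F$, an implication from $w$ clauses of $\hF$ is available to $\PPSZ_w$ on $F$.

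\subsection{Critical clauses and refutations}

For $B\subseteq V$, a \emph{$B$-clause} is a clause whose positive variables lie in $B$ and whose negative variables lie outside $B$. If $\alpha$ is $d$-isolated outside $L$, then $\hF$ contains a $B$-clause for every nonempty $B\subseteq W$ with $|B|\le d$. Every clause of $\hF$ has a positive variable, and it is \emph{critical for $x$} if $x$ is the only one. Thus a critical clause has two negative variables, and any other clause has at most one.

For $x\in W$, define
\[
 \Pi_x=\{v\in W:\ v\text{ has exactly one critical clause in }\hF,\text{ and that clause contains }\bar x\}.
\]
Note that $x\notin\Pi_x$. We divide $W$ into three classes. The class $\Cyc$ consists of those $x$ that have a critical clause with a negative variable in $\Pi_x$. Among the remaining variables, $\One$ consists of those with exactly one critical clause, and $\Two$ of those with at least two. If $x\in\One$ has the critical clause $(x\vee\bar y\vee\bar z)$, we call $y,z$ its \emph{children} and $x$ their \emph{parent}. Every parent of $y\in W$ belongs to $\Pi_y$.

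We identify $S\subseteq V$ with its indicator vector $(s_v)_{v\in V}$ and write $B+v$ for $B\cup\{v\}$. For $H\subseteq\hF$, let $f_{H,B}(S)=1$ if no assignment that is $0$ on $B$ and $1$ on $S\setminus B$ satisfies $H$, and let $f_{H,B}(S)=0$ otherwise. This function increases with $S$ and with $H$, and it does not depend on $s_v$ for $v\in B$. If $H$ implies a $B$-clause whose set of negative variables is $N$, then
\begin{equation}\label{eq:branch}
 f_{H,B}\ge\prod_{v\in N}\bigl(s_v\vee f_{H,B+v}\bigr),
\end{equation}
because a solution of $H$ that vanishes on $B$ also vanishes at some $v\in N$.

We will choose a subformula $F_x\subseteq\hF$ for each $x\in W$ and put
\[
 \omega_x(S)=1-f_{F_x,\{x\}}(S),\qquad \tom_x(S)=\omega_x(S\setminus\Pi_x).
\]
So $\omega_x$ indicates that $F_x$ fails to force $x$, and $\tom_x\ge\omega_x$ indicates that it fails to do so without help from $\Pi_x$.

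\subsection{The reference measure}

For $0<t\le1/2$, let
\[
 P=\frac t{1-t},\qquad Q=P^2,\qquad q=1-Q=\frac{1-2t}{(1-t)^2},\qquad \mu=\frac{1-2t}{2(1-t)}.
\]
Here $Q$ is the classical lower bound on the probability of being forced at time $t$. We use the identities
\[
 P=t+(1-t)Q,\qquad 1-P=(1-t)q,\qquad Q+t^2q=2tP,\qquad \int_0^{1/2}q\,dt=p_0.
\]
Put $t_v=t$ for $v\in W$ and $t_v=P$ for $v\in L$. We write $\E_t$, or simply $\E$, for expectation over independent bits $s_v$ with means $t_v$. By Harris's inequality~\cite{Harris}, two increasing functions of independent bits have nonnegative covariance.

\subsection{The circulation inequality}

For a real function $\phi$ of $S$, put $\partial_x\phi(S)=\phi(S+x)-\phi(S\setminus\{x\})$. A \emph{circulation} at time $t$ is a family $(j_x)_{x\in V}$ of real functions of $S$ such that
\begin{equation}\label{eq:divfree}
 \sum_{x\in V}\E_t[j_x\,\partial_x\phi]=0\qquad\text{for every }\phi.
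\end{equation}
Up to a constant factor, $j_x$ represents a relative change in the arrival rate of $x$. Taking $\phi=s_x$ shows that $\E_tj_x=0$. With
\[
 c=\ln2-\tfrac12=0.193147\ldots,
\]
the \emph{cost} of the circulation is
\begin{equation}\label{eq:cost}
 \mathcal C(t)=\sum_{x\in W}\E_t\Bigl[\omega_x\Bigl(\tfrac12+c\,(1+j_x)^2\Bigr)\Bigr]+\frac cq\sum_{y\in L}\E_t\bigl[j_y^2\bigr].
\end{equation}

\begin{proposition}[Circulation inequality]\label{prop:circ}
For every $k\ge1$ and $\delta>0$, there are $w_0$ and $n_0$ such that the following holds for $w\ge w_0$ and $n\ge n_0$. Suppose that each $F_x$ has at most $k$ clauses. For $0<t<1/2$, let $j$ be a circulation that is piecewise continuous in $t$ and satisfies $\sum_x\E_tj_x^2\le3n$. Then
\[
 -\ln\Prb[\PPSZ_w(F)=\alpha]\le\int_0^{1/2}\mathcal C(t)\,dt+\sum_{x\in W}\E_{1/2}\,\omega_x+(2p_0+\ln2)|L|+\delta n.
\]
\end{proposition}

The proof is in Appendix~\ref{app:circ}. For $j=0$ and $L=\emptyset$, the inequality leads back to the classical bound.

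\section{Analysis of Unique-\texorpdfstring{$3$}{3}-SAT}\label{sec:unique}

\subsection{The forcing estimates}

For $x\in W$, write
\[
 u_x=\E\,\omega_x,\qquad \tu_x=\E\,\tom_x,\qquad b_x=q-u_x.
\]
Thus $b_x$ is the surplus of $x$ over the classical estimate. For $y\in L$ we set $\tu_y=q$. The subformulas $F_x$ will depend on a height $h$. We write $a\lesssim b$ if $a\le b+e_h(t)$, where $e_h(t)$ depends only on $h$ and $t$ and tends to zero as $h\to\infty$.

\begin{proposition}[Forcing estimates]\label{prop:forcing}
For every $h$ there is a $k$ with the following property. If $\alpha$ is $(h+5)$-isolated outside $L$, then there are subformulas $F_x$, independent of $t$, each with at most $k$ clauses and containing a critical clause for $x$, such that $\E_{1/2}\,\omega_x\lesssim0$ and, for $0<t<1/2$:
\begin{enumerate}
\item[(a)] every $x\in W$ has $b_x\gtrsim0$ and $\tu_x-q\lesssim b_x/(1-2t)$;
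\item[(b)] every $x\in\One$ with children $y,z$ has $\tu_y+\tu_z-2q\lesssim b_x/(t(1-2t))$;
\item[(c)] every $x\in\Cyc$ has $b_x\gtrsim t^2q$;
\item[(d)] every $x\in\Two$ has $(1-\mu)u_x+\mu\tu_x\lesssim q-\beta$, where $\beta=\max\{0,\ t^2(1-2t)-t^4Q\}$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:forcing}. Parts (a) and (b) say that ignoring the sets $\Pi$ can hurt a variable, or its children, only if that variable has a proportional surplus.

\subsection{The circulation}

Fix $0<t<1/2$ and a parameter $\lambda=\lambda(t)\in[0,1]$. Put
\begin{equation}\label{eq:params}
 R=\frac{2P^2}{1+4P}=\frac{2t^2}{(1-t)(1+3t)},\qquad r=\lambda R,\qquad \eps=\frac r{1+r},\qquad \zeta_v=\frac{s_v}{t_v}-1.
\end{equation}
For a parent $x$ of $y$, let $z(x,y)$ be the other child of $x$. For every $y\in V$, define the noise
\[
 J_y=-\eps\sum_{x\text{ parent of }y}\zeta_x\Bigl(1+\tfrac12\zeta_{z(x,y)}\Bigr).
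\]
For $x\in\One$ with children $y,z$, define
\[
 O_x=\eps\,\zeta_y\Bigl(1+\tfrac12\zeta_z\Bigr)+\eps\,\zeta_z\Bigl(1+\tfrac12\zeta_y\Bigr)=\eps\Bigl(\frac{s_ys_z}{t_yt_z}-1\Bigr),
\]
and let $O_x=0$ for all other $x$. Finally, put
\[
 j_x=O_x+\frac{1-t_x}{1-t}\,J_x\qquad(x\in V).
\]

\begin{lemma}[Circulation and orthogonality]\label{lem:flow}
The family $j$ is a circulation with $\sum_x\E j_x^2\le3n$. If $y$ has $n_y$ parents, then $\E J_y^2\le n_y\eps^2/(2R)$. If moreover $y\in W$, then
\[
 \E[\tom_yJ_y]=0,\qquad \E[\tom_yJ_y^2]\le n_y\frac{\eps^2}{2R}\,\tu_y.
\]
\end{lemma}

\begin{proof}
For every function $\psi$, we have $\E[\zeta_v\psi]=(1-t_v)\E[\partial_v\psi]$. Let $x$ have children $y,z$, and put $\rho=1+\zeta_z/2$. Since $\rho$ depends on neither $s_x$ nor $s_y$,
\[
 \E[\zeta_y\rho\,\partial_x\phi]=(1-t_y)\E[\rho\,\partial_x\partial_y\phi]=\frac{1-t_y}{1-t}\E[\zeta_x\rho\,\partial_y\phi].
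\]
The two terms that the pair $(x,y)$ contributes to~\eqref{eq:divfree} therefore cancel.

Now let $\psi\ge0$ be a decreasing function that does not depend on the parents of $y$. Both $\psi=1$ and $\psi=\tom_y$ qualify. Averaging over $s_x$ shows that the term of $x$ in $\E[\psi J_y]$ vanishes.

Consider two parents $x\ne x'$ of $y$. If $z(x,y)=x'$ and $z(x',y)=x$, then the child $x'$ of $x$ lies in $\Pi_x$, which contradicts $x\notin\Cyc$. So, say, $z(x',y)\ne x$. Then $s_x$ enters the cross term of $x$ and $x'$ in $\E[\psi J_y^2]$ only through one factor $\zeta_x$, and this term vanishes.

For the diagonal terms, $\E\zeta_x^2=1/P$ and $\E\zeta_z^2\le1/P$. As $\rho$ is positive and increasing, Harris's inequality gives
\[
 \E[\psi\zeta_x^2\rho^2]=\frac1P\E[\psi\rho^2]\le\frac1P\Bigl(1+\frac1{4P}\Bigr)\E\psi=\frac{\E\psi}{2R}.
\]
This proves the bounds on $J_y$. Finally, $\eps\le R\le2t^2\le t$, so $\E O_x^2\le\eps^2/t^2\le1$ and $\sum_y\E J_y^2\le nR\le n/2$. Hence $\sum_x\E j_x^2\le2(n+n/2)$.
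\end{proof}

\subsection{Charges}

We distribute the cost over the variables of $W$ so that each parent pays for the noise it sends. For $x\notin\One$, define
\[
 \ch_x=\tfrac12u_x+c\bigl((1-\lambda)u_x+\lambda\tu_x\bigr)=(\ln2-c\lambda)u_x+c\lambda\tu_x.
\]
For $x\in\One$ with children $y,z$, define
\[
 \ch_x=\tfrac12u_x+\frac c{(1+r)^2}\Bigl((1-\lambda)u_x+\lambda\tu_x+\frac r2(\tu_y+\tu_z)\Bigr).
\]

\begin{lemma}[Distribution of the cost]\label{lem:charges}
We have $\mathcal C(t)\le\sum_{x\in W}\ch_x$.
\end{lemma}

\begin{proof}
If $\lambda=0$, then $j=0$ and equality holds. Let $\lambda>0$. Put $a_x=1-\eps=1/(1+r)$ for $x\in\One$, and $a_x=1$ otherwise. If $x\in\One$ and $\omega_x=1$, then its children are not both in $S$, so $O_x=-\eps$. Thus $1+j_x=a_x+J_x$ whenever $x\in W$ and $\omega_x=1$. By convexity and $\omega_x\le\tom_x$,
\[
 \omega_x(1+j_x)^2\le(1-\lambda)a_x^2\,\omega_x+\lambda\,\tom_x\,(a_x+J_x/\lambda)^2.
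\]
Lemma~\ref{lem:flow} now gives
\[
 \E[\omega_x(1+j_x)^2]\le a_x^2\bigl((1-\lambda)u_x+\lambda\tu_x\bigr)+n_x\frac{\eps^2}{2\lambda R}\,\tu_x.
\]
For $y\in L$, we have $j_y=qJ_y$ and $\tu_y=q$, so $\E j_y^2/q\le n_y\eps^2\tu_y/(2\lambda R)$ as well. Split each term containing $n_x$ or $n_y$ equally among the parents of that variable. Since $\eps^2/(2\lambda R)=r/(2(1+r)^2)$, the resulting shares are the charges.
\end{proof}

Call $\lambda\in[0,1]$ \emph{admissible} at $t$ if
\begin{equation}\label{eq:admissible}
 \frac\lambda\mu\le1+\frac1{2c}
 \qquad\text{and}\qquad
 \frac\lambda\mu+\frac r{2t(1-2t)}\le1+\frac{(1+r)^2}{2c}.
\end{equation}

\begin{lemma}[Gain in each class]\label{lem:gains}
If $\lambda$ is admissible, then every variable $x$ of a class $X\in\{\One,\Cyc,\Two\}$ satisfies $\ch_x\lesssim q\ln2-g_X$, where
\[
 g_{\One}=cq\,\frac r{1+r},\qquad g_{\Cyc}=t^2q\ln2-2c\lambda tP,\qquad g_{\Two}=\beta\ln2.
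\]
\end{lemma}

\begin{proof}
Let $x\in\One$. Substitute $u_x=q-b_x$ and Proposition~\ref{prop:forcing}(a),(b). Using $1+1/(1-2t)=1/\mu$, we obtain
\[
 \ch_x\lesssim\frac q2+\frac{cq}{1+r}-b_x\left[\frac12+\frac c{(1+r)^2}\Bigl(1-\frac\lambda\mu-\frac r{2t(1-2t)}\Bigr)\right].
\]
The bracket is nonnegative by the second condition in~\eqref{eq:admissible}, and $b_x\gtrsim0$. The first two terms add up to $q\ln2-g_{\One}$.

Let $x\in\Cyc$. Part (c) and $\tu_x\le1$ give
\[
 \ch_x\lesssim(\ln2-c\lambda)(q-t^2q)+c\lambda=q\ln2-t^2q\ln2+c\lambda(Q+t^2q),
\]
and $Q+t^2q=2tP$.

Let $x\in\Two$. The first condition in~\eqref{eq:admissible} says that $c\lambda\le\mu\ln2$. Since $u_x\le\tu_x$, we get $\ch_x\le((1-\mu)u_x+\mu\tu_x)\ln2$, and part (d) applies.
\end{proof}

\subsection{Proof of Theorem~\texorpdfstring{\ref{thm:main}}{1.1}}

We specify $\lambda=r/R$ through
\begin{equation}\label{eq:schedule}
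 r(t)=\begin{cases}
 R(t),&0<t\le0.3,\\
 2/15,&0.3<t\le0.4,\\
 1/11,&0.4<t\le0.44,\\
 0,&0.44<t<0.5.
 \end{cases}
\end{equation}
Appendix~\ref{app:numbers} shows that this choice is admissible and that
\begin{equation}\label{eq:integrals}
 \int_0^{1/2}g_X\,dt>0.00601\ln2\qquad\text{for each }X\in\{\One,\Cyc,\Two\}.
\end{equation}
We prove the theorem in the following stronger form.

\begin{theorem}[Solutions isolated outside a set]\label{thm:strong}
There are $d,w_0,n_0$ such that the following holds for $w\ge w_0$ and $n\ge n_0$. If a satisfying assignment $\alpha$ of a 3-CNF formula $F$ on $n$ variables is $d$-isolated outside $L$, then
\[
 \Prb[\PPSZ_w(F)=\alpha]\ge2^{-(p_0-\gamma)n-1.735|L|}.
\]
\end{theorem}

\begin{proof}
All charges lie in $[0,1]$ and the functions $g_X$ are bounded, so the errors $e_h(t)$ in Lemma~\ref{lem:gains} can be taken uniformly bounded. By dominated convergence and~\eqref{eq:integrals}, there is a height $h$, independent of the formula, for which every $x\in W$ satisfies
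\[
 \int_0^{1/2}\ch_x\,dt+\E_{1/2}\,\omega_x\le(p_0-0.006005)\ln2.
\]
Put $d=h+5$ and take $k$ from Proposition~\ref{prop:forcing}. Apply Proposition~\ref{prop:circ} with $\delta=0.000005\ln2$. By Lemmas~\ref{lem:flow} and~\ref{lem:charges},
\[
 -\log_2\Prb[\PPSZ_w(F)=\alpha]\le(p_0-0.006005)(n-|L|)+\Bigl(1+\frac{2p_0}{\ln2}\Bigr)|L|+0.000005\,n.
\]
The coefficient of $n$ is $p_0-\gamma$, and that of $|L|$ is $1.7343\ldots$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:isolated}]
Take $L=\emptyset$. A unique solution is $d$-isolated, and $2^{p_0-\gamma}=1.301607\ldots$. This proves the theorem.

The events that PPSZ returns different solutions are disjoint, which bounds the number of $d$-isolated solutions. In an OR of 3-CNF formulas for the code, each formula accepts only codewords, so all of its solutions are $d$-isolated. At least $2^{(1-p_0+\gamma)n-o(n)}$ formulas are therefore needed, and $1-p_0+\gamma>0.6197$.
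\end{proof}

\section{Extension to general \texorpdfstring{$3$}{3}-SAT}\label{sec:general}

Let $\pi$ be an order and $\alpha$ a solution of $F$. A variable is \emph{liquid} if, after its predecessors have been set according to $\alpha$, both of its values extend to solutions. Let $L(\pi,\alpha)$ be the set of liquid variables, and let $I(\pi,\alpha)$ be its size. Setting each liquid variable by a fair coin, and every other variable to its only feasible value, produces $\alpha$ with probability $2^{-I(\pi,\alpha)}$. These weights therefore sum to one for each $\pi$. For uniform $\pi$, put
\[
 \bar I=\E_\pi\sum_\alpha2^{-I(\pi,\alpha)}I(\pi,\alpha).
\]
We use Theorems~1.10 and~1.17 of~\cite{SS}, in the form given in~\cite[Appendix~C]{JC}.

\begin{importedtheorem}[Scheder--Steinberger]\label{thm:SS}
Let $p_*=1-1/(2\ln2)$. There are numbers $p_w\ge p_0$, with $p_w\to p_0$ as $w\to\infty$, such that every satisfiable 3-CNF formula $F$ on $n$ variables has
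\[
 \Prb[\PPSZ_w(F)\text{ succeeds}]\ge2^{-p_wn+(p_w-p_*)\bar I}.
\]
\end{importedtheorem}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
Suppose first that $\bar I\ge0.0071n$. Since $p_0-p_*>0.1076$, we have $(p_w-p_*)\bar I>0.000763n$. The imported theorem gives the claim once $p_w-p_0\le0.000003$.

Suppose now that $\bar I<0.0071n$. The first variable in $\pi$ at which another solution differs from $\alpha$ is liquid. Hence $\alpha$ is $d$-isolated outside $L(\pi,\alpha)$ for every $d$. Apply Theorem~\ref{thm:strong} to each solution, sum over the solutions, and average over $\pi$. By Jensen's inequality,
\[
 \Prb[\PPSZ_w(F)\text{ succeeds}]
 \ge2^{-(p_0-\gamma)n}\,\E_\pi\sum_\alpha2^{-I(\pi,\alpha)}2^{-0.735I(\pi,\alpha)}
 \ge2^{-(p_0-\gamma)n-0.735\bar I}.
\]
This suffices because $0.006-0.735\cdot0.0071>0.00078$. Finally, $2^{p_0-\eta}=1.30634\ldots$.
\end{proof}

\appendix

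\section{Proofs of the forcing estimates}\label{app:forcing}

Assume that $\alpha$ is $(h+5)$-isolated outside $L$, and let $0<t\le1/2$. Define
\[
 Q_0=0,\qquad P_i=t+(1-t)Q_i,\qquad Q_{i+1}=P_i^2.
\]
The fixed points of this recursion are $Q$ and $1$, so $Q_i\uparrow Q$ and $P_i\uparrow P$. Call a subformula of $\hF$ \emph{bounded} if it is chosen independently of $t$ and its size is bounded in terms of $h$ alone. Every lower bound below remains true when clauses are added to $H$.

\subsection{Avoiding one variable}

We use the following fact twice. Suppose that $x\in B$ and $v\in\Pi_x\setminus B$.
\begin{equation}\label{eq:spent}
 \text{A $(B+v)$-clause of $\hF$ containing the literal $v$ has at most one negative variable.}
\end{equation}
Otherwise it would be the critical clause of $v$, which contains $\bar x$ and so is not a $(B+v)$-clause. Part (i) of the next lemma is the classical estimate of~\cite{PPSZ}.

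\begin{lemma}[Tree bound]\label{lem:tree}
Let $\emptyset\ne B\subseteq W$ and $|B|+i\le h+5$.
\begin{enumerate}
\item[(i)] Some bounded $H$ has $\E f_{H,B}\ge Q_i$.
\item[(ii)] If $x\in B$ and $v\in\Pi_x\setminus B$, then some bounded $H$ has $\E[f_{H,B}\mid s_v=0]\ge Q_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being trivial. For (i), let $H$ consist of a $B$-clause together with the subformulas obtained at level $i-1$ for $B+y$, where $y$ ranges over its negative variables in $W$. Each factor in~\eqref{eq:branch} has mean at least $P_{i-1}$. For $y\in W$, this holds because $s_y$ is independent of $f_{H,B+y}$. For $y\in L$, it holds because $\E s_y=P$. There are at most two factors, so Harris's inequality gives (i).

For (ii), take a $B$-clause $C$ and a $(B+v)$-clause $C'$. If $\bar v\notin C$, use $C$. If $v\notin C'$, use $C'$. Otherwise use their resolvent on $v$, which has at most two negative variables by~\eqref{eq:spent}. In each case, $\{C,C'\}$ implies a $B$-clause with at most two negative variables, neither equal to $v$. The argument for (i) now applies under the product measure with $s_v=0$.
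\end{proof}

\begin{lemma}[Surplus from a cycle]\label{lem:bonus}
Let $x\in B\subseteq W$ and $|B|+i\le h+4$. Suppose that some $B$-clause of $\hF$ has at most one negative variable, or has a negative variable in $\Pi_x$. Then some bounded $H$ has
\[
 \E f_{H,B}\ge t^2+(1-t^2)Q_i.
\]
\end{lemma}

\begin{proof}
If the clause has at most one negative variable, then~\eqref{eq:branch} and Lemma~\ref{lem:tree}(i) give the larger bound $t+(1-t)Q_i$. Otherwise its negative variables are some $v\in\Pi_x$ and some $z$. Let $H$ contain the clause, the subformula of Lemma~\ref{lem:tree}(ii), and, if $z\in W$, the subformula of Lemma~\ref{lem:tree}(i) for $B+z$. By~\eqref{eq:branch} and monotonicity,
\[
 \E[f_{H,B}\mid s_v=1]\ge\E[s_z\vee f_{H,B+z}\mid s_v=1]\ge\E[s_z\vee f_{H,B+z}]\ge P_i.
\]
Hence $\E f_{H,B}\ge tP_i+(1-t)Q_i=t^2+(1-t^2)Q_i$.
\end{proof}

\subsection{Ignoring all parents}

It may be impossible to avoid all of $\Pi_x$. We show that the classical bound nevertheless survives if all of $\Pi_x$ is ignored with probability $\mu$. Fix $x\in W$, and let $\xi$ be an additional independent bit with $\Prb[\xi=0]=\mu$. For disjoint sets $B$ and $A$ with $A\subseteq\Pi_x$, put
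\[
 Y^A_{H,B}=\begin{cases}f_{H,B\cup A}(S),&\xi=1,\\ f_{H,B}(S\setminus\Pi_x),&\xi=0.\end{cases}
\]
An assignment that is $0$ on $B\cup A$ and $1$ on $S\setminus(B\cup A)$ is in particular $0$ on $B$ and $1$ on $S\setminus(\Pi_x\cup B)$. So $Y^A_{H,B}$ is increasing in $\xi$ as well as in $S$.

\begin{lemma}[Mixed bound]\label{lem:mixture}
Let $x\in B\subseteq W\setminus\Pi_x$ and $|B|+i\le h+3$. There is a bounded $H$ such that $\E Y^A_{H,B}\ge Q_i$ for every $A\subseteq\Pi_x$ with $|A|\le1$.
\end{lemma}

\begin{proof}
We again use induction on $i$. Suppose first that some $B$-clause of $\hF$ has its set $N$ of negative variables disjoint from $\Pi_x$. It is then also a $(B\cup A)$-clause. If $H$ contains it, then~\eqref{eq:branch}, applied for each value of $\xi$, gives
\[
 Y^A_{H,B}\ge\prod_{y\in N}\bigl(s_y\vee Y^A_{H,B+y}\bigr).
\]
The induction step is now the same as in Lemma~\ref{lem:tree}(i).

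Otherwise every $B$-clause has a negative variable in $\Pi_x$, and Lemma~\ref{lem:bonus} gives a subformula $H_0$ for $B$. That lemma also applies to $B+v$ for each $v\in\Pi_x$, since a $(B+v)$-clause either is a $B$-clause or is covered by~\eqref{eq:spent}. Let $H$ be the union of $H_0$ and the subformulas for those $v\in\Pi_x$ that occur in $H_0$. This union is bounded. For all other $v\in\Pi_x$, we have $f_{H_0,B+v}=f_{H_0,B}$. So for every permitted $A$,
\[
 \E Y^A_{H,B}\ge(1-\mu)\E f_{H,B\cup A}\ge\frac{t^2+(1-t^2)Q_i}{2(1-t)}\ge Q_i.
\]
The last inequality is equivalent to $Q_i\le t^2/(1-t)^2=Q$.
\end{proof}

\subsection{Two critical clauses}

\begin{lemma}[Surplus from a second clause]\label{lem:two}
If $x\in\Two$, then some bounded $H$ has $\E Y^\emptyset_{H,\{x\}}\gtrsim Q+t^2(1-2t)-t^4Q$.
\end{lemma}

\begin{proof}
Take two critical clauses for $x$. Their negative variables lie outside $\Pi_x$. Let $H$ contain both clauses and the subformulas of Lemma~\ref{lem:mixture}, with $i=h$, for all sets $B\subseteq W$ that consist of $x$ and at most two of these variables. Abbreviate $Y^\emptyset_{H,B}$ to $Y_B$.

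Suppose that the sets of negative variables are $\{y,z\}$ and $\{y,z'\}$. A solution of $H$ with $x=0$ has $y=0$ or $z=z'=0$. Hence
\[
 Y_{\{x\}}\ge\bigl(s_y\vee Y_{\{x,y\}}\bigr)\bigl(s_z\vee s_{z'}\vee Y_{\{x,z,z'\}}\bigr).
\]
The first factor has mean at least $P_h$. The second vanishes with probability at most $(1-t)^2(1-Q_h)$; if $z$ or $z'$ lies in $L$, this follows from $1-P=(1-t)q$. By Harris's inequality,
\[
 \E Y_{\{x\}}\gtrsim P\bigl(1-(1-t)^2q\bigr)=2tP=Q+t^2q,
\]
which is enough because $q\ge1-2t$.

Now suppose that the two sets are disjoint, say $\{y_1,y_2\}$ and $\{z_1,z_2\}$. If one of these four variables $v$ lies in $L$, write $s_v=s'_v\vee e_v$ with independent bits of means $t$ and $Q$. If it lies in $W$, put $s'_v=s_v$. For $a,b\in\{1,2\}$, let $Y_{ab}=Y_{\{x,y_a,z_b\}}$ when $y_a,z_b\in W$. Otherwise let $Y_{ab}=e_v$ for some $v\in\{y_a,z_b\}\cap L$. In both cases, $Y_{ab}$ is increasing, has mean at least $Q_h$, and does not depend on $s'_{y_a}$ or $s'_{z_b}$. Moreover,
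\[
 Y_{\{x\}}\ge\prod_{a,b}\bigl(s'_{y_a}\vee s'_{z_b}\vee Y_{ab}\bigr).
\]

Fix all bits except $s'_{y_1}$. The factors with $a=1$ depend on this bit only through its displayed occurrences, and the other factors depend on it only through $Y_{2b}$. Both groups are increasing in the bit. Replacing the displayed occurrences by one fresh independent copy therefore does not increase the expectation. Do the same for $y_2,z_1,z_2$.

Condition on the four fresh bits and apply Harris's inequality to the $Y_{ab}$. This gives $\E Y_{\{x\}}\ge\E\,Q_h^{N_1N_2}$, where $N_1,N_2$ are independent binomial variables with parameters $2$ and $1-t$. As $h\to\infty$, the right side tends to
\[
 t^2+2t(1-t)Q+(1-t)^2\bigl(t+(1-t)Q^2\bigr)^2.
\]
Subtract $Q=t^2+2t(1-t)Q+(1-t)^2Q^2$. Using $(1-t)^2Q=t^2$, the difference is at least
\[
 (1-t)^2\bigl(t^2+2t(1-t)Q^2-Q^2\bigr)=t^2(1-2t)-t^4Q.\qedhere
\]
\end{proof}

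\subsection{Proof of Proposition~\texorpdfstring{\ref{prop:forcing}}{3.1}}

For $x\in W$, let $H_x$ be the subformula of Lemma~\ref{lem:mixture} for $B=\{x\}$ and $i=h$. Let $F_x$ contain $H_x$ and a critical clause for $x$. If $x\in\One$, add $H_y$ for each child $y\in W$. If $x\in\Cyc$, add the subformula of Lemma~\ref{lem:bonus} for $B=\{x\}$ and $i=h$. If $x\in\Two$, add the subformula of Lemma~\ref{lem:two}. All $F_x$ are bounded.

Lemma~\ref{lem:mixture} with $A=\emptyset$ gives
\begin{equation}\label{eq:mixed}
 u_x\le(1-\mu)u_x+\mu\tu_x\le1-Q_h.
\end{equation}
At $t=1/2$, the right side tends to zero. For $t<1/2$, we have $(1-\mu)/\mu=1/(1-2t)$, and (a) follows. Part (c) is Lemma~\ref{lem:bonus}, since $t^2+(1-t^2)Q=Q+t^2q$. Part (d) combines~\eqref{eq:mixed} with Lemma~\ref{lem:two}.

For (b), let $x\in\One$. For a child $y\in W$, put $b'_y=\E f_{H_y,\{x,y\}}-Q$. Since $x\in\Pi_y$, Lemma~\ref{lem:mixture} applies to $y$ with $B=\{y\}$ and $A=\{x\}$. Together with $H_y\subseteq F_y$ and monotonicity in $\xi$, it yields
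\[
 b'_y\gtrsim0,\qquad \tu_y-q\lesssim\frac{b'_y}{1-2t}.
\]
For a child $y\in L$, both statements hold with $b'_y=0$. Now apply~\eqref{eq:branch} to the critical clause of $x$. By Harris's inequality,
\[
 Q+b_x=1-u_x\ge\bigl(P+(1-t)b'_y\bigr)\bigl(P+(1-t)b'_z\bigr)\gtrsim Q+t(b'_y+b'_z).
\]
This proves (b).\qed

\section{Numerical certificate}\label{app:numbers}

\subsection{Admissibility}

We check~\eqref{eq:admissible} for the choice~\eqref{eq:schedule}, using $1/(2c)>2.588$. The function $R$ increases with $t$, and $R(0.3)=18/133>2/15$. Hence $\lambda\le1$ throughout. For $t>0.44$, there is nothing more to check.

For $t\le0.3$, we have $\lambda/\mu=1/\mu\le3.5$, which gives the first condition. If $t\le1/4$, then $1/\mu\le3$ and $r/(2t(1-2t))\le t/(1-2t)\le1/2$. If $1/4\le t\le0.3$, then $r/(2t(1-2t))\le25r/6<r/c$. The right side of the second condition exceeds $3.588+r/c$, so that condition holds in both ranges.

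On each of the two middle intervals, $r$ is constant and $\lambda/\mu=r\Lambda(t)$, where
\[
 \Lambda=\frac{(1-t)^2(1+3t)}{t^2(1-2t)},\qquad
 (\ln\Lambda)''=\Bigl(\frac4{(1-2t)^2}-\frac2{(1-t)^2}\Bigr)+\Bigl(\frac2{t^2}-\frac9{(1+3t)^2}\Bigr)>0.
\]
The function $1/(2t(1-2t))$ is convex as well. Both left sides in~\eqref{eq:admissible} are therefore convex, and it is enough to check the endpoints.
\begin{center}
\small
\begin{tabular}{@{}ccccc@{}}
\toprule
$r$ & $t$ & first left side & second left side & second right side\\
\midrule
$2/15$ & $0.30$ & $<3.45$ & $<4.01$ & $>4.32$\\
$2/15$ & $0.40$ & $=3.30$ & $<4.14$ & $>4.32$\\
$1/11$ & $0.40$ & $=2.25$ & $<2.82$ & $>4.07$\\
$1/11$ & $0.44$ & $<2.85$ & $<3.71$ & $>4.07$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{The three integrals}

The target in~\eqref{eq:integrals} is $0.00601\ln2<0.004166$.

\paragraph{The class $\One$.}
The substitution $v=1/(1-t)$ gives
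\begin{align*}
 \int_0^{0.3}\frac{qR}{1+R}\,dt&=\int_1^{10/7}\frac{2(2-v)(v-1)^2}{v(2v^2-1)}\,dv\\
 &=\left[-v+4\ln\frac{2v^2-1}v-\frac{11}{2\sqrt2}\ln\frac{\sqrt2\,v-1}{\sqrt2\,v+1}\right]_1^{10/7}>0.011745.
\end{align*}
An antiderivative of $q$ is $-2\ln(1-t)-t/(1-t)$. Rounded to seven decimals, its values at $0.3$, $0.4$, and $0.44$ are $0.2847785$, $0.3549846$, and $0.3739227$. On the two middle intervals, $r/(1+r)$ equals $2/17$ and $1/12$. Hence
\[
 \int_0^{1/2}g_{\One}\,dt>c\,(0.011745+0.008259+0.001578)>0.004168.
\]

\paragraph{The class $\Cyc$.}
We have $\int_0^{1/2}t^2q\,dt=4\ln2-11/4>0.022588$. Also $2\lambda tP=r(1+3t)$, which equals $2t^2/(1-t)$ on the first interval. Therefore
\[
 \int_0^{1/2}2\lambda tP\,dt=2\Bigl(\ln\frac{10}7-0.345\Bigr)+\frac2{15}\cdot0.205+\frac1{11}\cdot0.0904<0.058902,
\]
and $\int_0^{1/2}g_{\Cyc}\,dt>0.022588\ln2-0.058902\,c>0.00427$.

\paragraph{The class $\Two$.}
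Since $Q\le4/9$ for $t\le0.4$,
\[
 \int_0^{1/2}g_{\Two}\,dt\ge\ln2\int_0^{0.4}\Bigl(t^2-2t^3-\frac49t^4\Bigr)dt>0.0076\ln2.
\]

\section{The circulation inequality at finite strength}\label{app:circ}

We first prove the inequality for a process in which forced variables arrive faster than the others. We then show that PPSZ simulates this process at a larger, but still constant, strength.

\subsection{An accelerated process}

Fix $K\ge1$. Give each variable an independent uniform time $\pi_x\in[0,1]$. Give each $x\in W$, in addition, an independent Poisson process of \emph{marks} on $[0,1/2]$ with intensity $(K-1)/(1-t)$. Start with $X_0=\emptyset$. A variable $x$ enters the set $X_t$ at time $\pi_x$, or earlier at its first mark at which $\omega_x(X_{t-})=0$. The process stops at time $1/2$.

Call $x\in W$ \emph{counted} if it enters while $\omega_x=1$, or if $x\notin X_{1/2}$ and $\omega_x(X_{1/2})=1$. Let $G^*$ be the number of counted variables, and put $Z=\E\,2^{-G^*}$.

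\begin{lemma}[Bound for the accelerated process]\label{lem:accelerated}
For a circulation as in Proposition~\ref{prop:circ},
\[
 -\ln Z\le\int_0^{1/2}\mathcal C(t)\,dt+\sum_{x\in W}\E_{1/2}\,\omega_x+2p_0|L|+\frac nK.
\]
\end{lemma}

\begin{proof}
The process is Markov. A missing variable $x$ enters at rate $\kappa_x/(1-t)$, where $\kappa_x=K$ if $x\in W$ and $\omega_x=0$, and $\kappa_x=1$ otherwise. Put $\theta_x=1/2$ if $x\in W$ and $\omega_x=1$, and $\theta_x=1$ otherwise. Let $Z_t(S)$ be the analogue of $Z$ for the process started from $S$ at time $t$. Write $\phi_t=\ln Z_t$ and $g_x=\partial_x\phi_t$.

We first observe that $g_x\ge0$. Run the process from $S$ and from $S'\supseteq S$, with the same marks and the same times $\pi_v$, now uniform on $[t,1]$. The inclusion persists because each $\omega_v$ is decreasing. A variable counted in the larger process is, at that moment, missing and unforced in the smaller one. It is therefore counted there too.

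The backward equation is
\[
 -\frac{\partial}{\partial t}Z_t(S)=\sum_{x\notin S}\frac{\kappa_x}{1-t}\bigl(\theta_xZ_t(S+x)-Z_t(S)\bigr).
\]
Divide it by $Z_t(S)$ and take expectations under $\E_t$. None of $\kappa_x,\theta_x,g_x$ depends on $s_x$. Differentiating the product measure as well, we obtain
\begin{equation}\label{eq:derivative}
 \frac d{dt}\E_t\phi_t=\sum_{x\in V}\E_t\Bigl[\frac{dt_x}{dt}\,g_x-\frac{1-t_x}{1-t}\,\kappa_x\bigl(\theta_xe^{g_x}-1\bigr)+\sigma j_xg_x\Bigr],
 \qquad\sigma=\frac{2c}{\ln2}.
\end{equation}
The terms $\sigma j_xg_x$ have been added at no cost, by~\eqref{eq:divfree}. We now bound each bracket over all $g=g_x\ge0$, writing $j$ for $j_x$ and noting that $\sigma^2/2<c$.

\emph{Unforced variables of $W$.} The function $(e^v-1-v)/v^2=\int_0^1(1-s)e^{sv}\,ds$ is increasing, and it equals $c/(\ln2)^2$ at $v=-\ln2$. Apply this with $v=g-\ln2$, and put $\hat g=g/\ln2$. The bracket is
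\[
 1+g-\tfrac12e^g+\sigma jg\le\ln2-c(\hat g-1)^2+2cj\hat g=\tfrac12+c\bigl(2(1+j)\hat g-\hat g^2\bigr)\le\tfrac12+c(1+j)^2.
\]

\emph{Forced variables of $W$.} Since $e^g-1\ge g+g^2/2$ and $K\ge1$, the bracket is at most $\sigma jg-Kg^2/2\le cj^2/K$. These terms contribute at most $3cn/K\le n/K$ in total.

\emph{Variables of $L$.} The bracket is $\chi(g)+\sigma jg$, where $\chi(g)=g/(1-t)^2-q(e^g-1)$. The maximum of $\chi$ is at $g_0=-\ln(1-2t)>0$, and $\chi''\le-q$ on $[0,\infty)$. So the bracket is at most
\[
 \chi(g_0)-\frac q2(g-g_0)^2+\sigma jg\le\chi(g_0)+\sigma jg_0+\frac cq\,j^2.
\]
The middle term has mean zero. Since $dP/dt=(1-t)^{-2}$ and $e^{g_0}=(1+P)/(1-P)$,
\[
 \int_0^{1/2}\chi(g_0)\,dt=\int_0^1\ln\frac{1+P}{1-P}\,dP-1+p_0=2p_0.
\]

Integrate~\eqref{eq:derivative} from $0$ to $1/2$. The initial value of $\E_t\phi_t$ is $\ln Z$. Its final value is at least $-\sum_{x\in W}\E_{1/2}\,\omega_x$, because $\phi_{1/2}(S)=-\ln2\sum_{x\in W\setminus S}\omega_x(S)$. The lemma follows.
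\end{proof}

\subsection{Simulation by PPSZ}

Let $h_2$ denote the binary entropy function.

\begin{lemma}[Simulation]\label{lem:simulation}
For all $k,K\ge1$ and $0<\tau<1/2$, there is a $w_0$ such that the following holds. If each $F_x$ has at most $k$ clauses and $w\ge w_0$, then
\[
 \Prb[\PPSZ_w(F)=\alpha]\ge2^{-|L|-(h_2(\tau)+\tau)n-1}\,Z.
\]
\end{lemma}

\begin{proof}
Choose an integer $\ell$ with $(3ekK/\ell)^\tau\le1/8$. A \emph{chain} is a sequence of distinct variables $x_1,\dots,x_\ell\in W$ such that each $x_{i+1}$ occurs in $F_{x_i}$ and the variables have marks at strictly decreasing times. Chains depend only on the marks. Each variable has at most $K$ marks in expectation, so a given sequence is a chain with probability at most $K^\ell/\ell!$. These events are independent for disjoint sequences.

Let $M$ be the union of a maximal family of disjoint chains, and put $m=\lceil\tau n/\ell\rceil$. If $|M|\ge\tau n$, then there are $m$ disjoint chains. There are at most $2^n$ choices for the set of their first variables, and at most $(3k)^{\ell m}$ ways to continue them. Thus
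\[
 \Prb[|M|\ge\tau n]\le2^n\Bigl(\frac{(3kK)^\ell}{\ell!}\Bigr)^m\le2^n\Bigl(\frac{3ekK}\ell\Bigr)^{\tau n}\le4^{-n}\le\frac Z2,
\]
where the last step uses $Z\ge2^{-n}$. We can therefore fix the marks so that $|M|<\tau n$ and $\E_\pi2^{-G^*}\ge Z/2$.

Given the times $\pi$, consider any order that lists $M$ first and then lists the other variables by increasing $\pi$. We claim that every uncounted $x\in W\setminus M$ is forced in this order if $w\ge w_0=(3k)^\ell$.

Let $s$ be the time at which $x$ enters, or $s=1/2$ if it never does. Almost surely, $s\le\pi_x$, and $F_x$ implies $x=1$ once the variables of $X_{s-}$ are set to $1$. Suppose that a variable $v\in X_{s-}$ occurs in $F_x$ but does not precede $x$ in the order. Then $v\notin M$ and $\pi_v>\pi_x$. So $v$ entered at a mark $s'<s$, and $F_v$ implies $v=1$ once the variables of $X_{s'-}$ are set to $1$. Add $F_v$, and treat in the same way those variables of $F_v$ that lie in $X_{s'-}$ but do not precede $x$.

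Along a branch of this recursion, the added variables are distinct, lie outside $M$, and have marks at decreasing times. By maximality of the family, a branch contains fewer than $\ell$ of them. We thus collect at most $k\sum_{i<\ell}(3k)^i\le(3k)^\ell$ clauses. By induction from the leaves, they imply $x=1$ once the predecessors of $x$ are set to $1$. This proves the claim.

Such an order consequently has at most $G^*+|L|+|M|$ guesses. A uniform order lists $M$ first with probability $\binom n{|M|}^{-1}\ge2^{-h_2(\tau)n}$, and the remaining variables are then in uniform order. The lemma follows from~\eqref{eq:success}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:circ}]
Choose $K\ge\max\{1,3/\delta\}$, and choose $\tau$ with $h_2(\tau)+\tau\le\delta/3$. Take $w_0$ from Lemma~\ref{lem:simulation}, and let $n_0\ge3/\delta$. Lemmas~\ref{lem:accelerated} and~\ref{lem:simulation} together give the stated bound.
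\end{proof}

\end{document}
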